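\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{notations}[theorem]{Notations}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\pf}{\noindent{\bf Proof.~}}
\newcommand{\eop}{\hfill\rule{2mm}{2mm}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bX}{{\bf X}}
\newcommand{\bY}{{\bf Y}}
\title{{\Large A counterexample to the complete intersection\\
conjecture of Murthy}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}: {\it The main theorem of \cite{M0} asserts that
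$\mu(I)=\mu(I/I^2)$ for ideals $I\subseteq R[X]$ containing a monic
polynomial, over suitable regular rings $R$, and that generators of $I/I^2$
lift to generators of $I$. This theorem cannot be proved, because it is
false. The lifting assertion was already known to fail. We show that the
equality fails as well, and that Murthy's conjecture is false over every
field, even for prime ideals of smooth varieties. Over $\BR$ the proof uses
only the degree of a map between spheres. We also determine the pairs
$(\mu(I/I^2),\dim R[X]/I)$ for which the equality always holds.}

\section{Introduction}

Write $\mu(M)$ for the least number of generators of a module $M$. An ideal
$I$ of a noetherian ring satisfies $\mu(I/I^2)\leq\mu(I)\leq\mu(I/I^2)+1$.
The following conjecture, which grew out of a question in \cite{M}, predicts
which of the two values occurs in a polynomial ring.

\begin{conjecture}[Murthy]\label{Murthy}
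If $k$ is a field, every proper ideal $I$ of $k[X_1,\ldots,X_N]$ satisfies
$\mu(I)=\mu(I/I^2)$.
\end{conjecture}

Mohan Kumar \cite{Mk2} proved this when $\mu(I/I^2)\geq\dim(A/I)+2$, where
$A$ is the polynomial ring. Mandal \cite{M2} extended that result to ideals of
$R[X]$ containing a monic polynomial, and Das \cite{D} lowered the bound by
one for affine algebras over $\overline{\BF}_p$. Building on Fasel's paper
\cite{F}, Mandal stated the following as \cite[Theorem 1.3]{M0}.

\begin{claim}\label{claim}
Let $k$ be an infinite field of characteristic $\neq2$ and $R$ a regular
$k$-algebra, where either $k$ is perfect or $R$ is smooth and essentially of
finite type over $k$. If a proper ideal $I$ of $A=R[X]$ contains a monic
polynomial, then
\begin{enumerate}
\item[{\rm(a)}] $\mu(I)=\mu(I/I^2)$;
\item[{\rm(b)}] for $n\geq2$, every system of $n$ generators of $I/I^2$ lifts
to a system of generators of $I$.
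\end{enumerate}
\end{claim}

The proofs in \cite{F,M0} were withdrawn in the errata \cite{F2,M3}. Part (b)
is contradicted by \cite[Example 3.15]{BS} and \cite[Example 2.4]{MMu} for
$n=2$, and by the examples of Mandal and Murthy in \cite{M3} for $n\geq3$.
The ideals in \cite{BS,M3} are complete intersections, so they say nothing
against (a) or (\ref{Murthy}). To my knowledge, these two statements have
remained open.

This article gives a short disproof of (a), so there is no proof of
(\ref{claim}), simple or otherwise, even with (b) deleted. The quickest
example is the ideal
$$
(X_1,X_2,X_3)\cap(X_1^2+X_2^2+X_3^2-1,\;U_2,\;U_3)
\subseteq\BR[X_1,X_2,X_3,U_2,U_3]
$$
of a plane and a sphere that are linked in $\BR^5$. Its conormal module is
free of rank three, but it needs four generators (\ref{real}). With a split
quadric in place of the sphere, the construction works over all fields.

\begin{theorem}\label{main}
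Let $k$ be any field and $n\geq3$. In the polynomial ring
$A=k[X_1,\ldots,X_n,Y_1,\ldots,Y_n,U_2,\ldots,U_n]$, put
$$
I=(X_1,\ldots,X_n)\cap\Big(\sum_{i=1}^nX_iY_i-1,\;U_2,\ldots,U_n\Big).
$$
Then $I$ has height $n$ and $I/I^2$ is a free $A/I$-module of rank $n$, but
$\mu(I)=n+1$. After a linear change of variables, $I$ contains a monic
polynomial in $X_1$. Hence {\rm(\ref{Murthy})} and {\rm(\ref{claim})(a)} are
false.
\end{theorem}

The variety need not be disconnected.

\begin{theorem}\label{prime}
Let $k$ be any field and $n\geq3$. There is a prime ideal $L$ of height $n$
in a polynomial ring in $4n-1$ variables over $k$ such that $L/L^2$ is free of
rank $n$, the scheme $V(L)$ is isomorphic to a principal open subset of
$\BA^{3n-1}_k$, and $\mu(L)=n+1$.
\end{theorem}

The next theorem is the best form of (\ref{claim})(a) that can be stated in
terms of $\mu(I/I^2)$ and $\dim(A/I)$. Its first part is known. The second
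part shows that the bound of Mohan Kumar and Mandal is sharp for every
$n\geq3$.

\begin{theorem}\label{range}
Fix integers $n\geq1$ and $d\geq0$. Consider ideals $I$ of $A=R[X]$, with $R$
noetherian, that contain a monic polynomial and satisfy $\mu(I/I^2)=n$ and
$\dim(A/I)=d$.
\begin{enumerate}
\item If $n\leq2$ or $n\geq d+2$, then every such ideal has $\mu(I)=n$.
\item If $3\leq n\leq d+1$, then there is such an ideal with $\mu(I)=n+1$,
where $R$ is a polynomial ring over a field of characteristic zero.
\end{enumerate}
\end{theorem}

The closest earlier work is that of Mandal and Murthy in \cite[\S2]{M3}. They
use the same two quadrics $f=0$, and the same non-completable row, to show
that the generators $X_1f,\ldots,X_nf$ of $(f)/(f)^2$ do not lift. The new
step is to put that row into the ideal, by adding the linear component
$X_1=\cdots=X_n=0$, and to raise the height of the quadric to $n$ by the
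variables $U_j$. The obstruction then applies to every system of $n$
generators. For the analogous problem in differential topology, see
\cite{BK}.

In \S\ref{secIdeal} we construct the ideals and treat the real example. That
section is self-contained and suffices to refute (\ref{Murthy}) and
(\ref{claim}). In \S\ref{secHomotopy} we prove (\ref{main}), and in
\S\ref{secCons} we deduce (\ref{prime}). The proof of (\ref{range}) is in
\S\ref{secMonic}. No result of \cite{F,M0} is used.

\section{The linked ideal}\label{secIdeal}

Rings are commutative and noetherian. A row of length $n$ over a ring $B$ is
{\it completable} if it is the first row of a matrix in $GL_n(B)$. A
unimodular row is completable if and only if the kernel of the corresponding
surjection $B^n\to B$ is free.

\begin{notations}\label{nota}
Fix a field $k$ and integers $n\geq2$, $m\geq0$. Put
$$
C=k[X_1,\ldots,X_n,Y_1,\ldots,Y_m],\qquad \bX=(X_1,\ldots,X_n),
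$$
and let $\fa$ be the ideal of $C$ generated by the entries of $\bX$. Fix a
nonconstant $f\in C$ with $f+1\in\fa$, and put $B=C/fC$. Thus $\bX$ is a
unimodular row over $B$. In $A=C[U_2,\ldots,U_n]$, define
$$
J_1=\fa A,\qquad J_2=(f,U_2,\ldots,U_n)A,\qquad I(f)=J_1\cap J_2.
$$
Since $J_1+J_2=A$, we also have $I(f)=J_1J_2$.
\end{notations}

We first recall a standard fact (see \cite{Mk1}). Suppose
$I=(a_1,\ldots,a_n)+I^2$ is an ideal in a ring. Modulo $(a_1,\ldots,a_n)$ it
equals its square, so it is generated by an idempotent. Hence there is an
element $e$ with
\begin{equation}\label{idem}
I=(a_1,\ldots,a_n,1-e),\qquad e-e^2\in(a_1,\ldots,a_n).
\end{equation}
In particular, $\mu(I)\leq n+1$.

\begin{lemma}\label{conormal}
The ideal $I=I(f)$ has height $n$, the dimension of $A/I$ is $n+m-1$, and
$I/I^2$ is free of rank $n$ over $A/I$. Moreover, $A=R[X_1]$ for a polynomial
ring $R$ over $k$, in such a way that $I$ contains a monic polynomial.
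\end{lemma}
\pf Each $J_i$ is generated by a regular sequence of length $n$. This gives
the height and the dimension, and shows that $J_i/J_i^2$ is free of rank $n$
over $A/J_i$. As the $J_i$ are comaximal,
$$
A/I\cong A/J_1\times A/J_2,\qquad I/I^2\cong J_1/J_1^2\times J_2/J_2^2.
$$
So $I/I^2$ is free of rank $n$. Finally, put $V=U_2-X_1$, and let $R$ be
generated by $V$ and all the variables other than $X_1,U_2$. Then $A=R[X_1]$
and $X_1^2+VX_1=X_1U_2\in I$. \eop

The following lemma is the main step.

\begin{lemma}\label{key}
Suppose $I(f)$ is generated by $n$ elements. Then there is a row $G\in C^n$
whose entries generate $\fa$ and whose image in $B^n$ is completable.
\end{lemma}
\pf Let $F\in A^n$ be a row of generators of $I=I(f)$. Setting all $U_j=0$
maps $I=J_1J_2$ onto $f\fa$. Therefore
$$
F=fG+U_2H_2+\cdots+U_nH_n,\qquad G\in C^n,\quad H_j\in A^n,
$$
where the entries of $fG$ generate $f\fa$. Since $C$ is a domain, the entries
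of $G$ generate $\fa$.

We have $I+J_2^2=(J_1+J_2)J_2=J_2$. So the entries of $F$ generate
$J_2/J_2^2$, which is free over $A/J_2=B$ with basis $f,U_2,\ldots,U_n$. The
matrix expressing them in this basis has rows $G,H_2,\ldots,H_n$. It is
therefore invertible over $B$. \eop

For $G$ as in (\ref{key}), choose $n\times n$ matrices $M,M'$ over $C$ with
\begin{equation}\label{MM}
G=\bX M,\qquad \bX=GM'.
\end{equation}
Comparing linear terms in $\bX=\bX MM'$ shows that the constant term $M(0)$
lies in $GL_n(k)$.

\begin{theorem}\label{real}
Let $k=\BR$, $m=0$ and $f=X_1^2+\cdots+X_n^2-1$, where $n\geq3$ is odd. Then
$I=I(f)$ satisfies $\mu(I/I^2)=n$ and $\mu(I)=n+1$.
\end{theorem}
\pf By (\ref{conormal}) and (\ref{idem}), it is enough to exclude $\mu(I)=n$.
Suppose $\mu(I)=n$, and take $G$ and $M$ as above. The map $G:\BR^n\to\BR^n$
vanishes only at the origin, and $xM(tx)=G(tx)/t$ for $t>0$. Hence
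$$
(x,t)\mapsto xM(tx),\qquad x\in S^{n-1},\quad 0\leq t\leq1,
$$
is a homotopy in $\BR^n\setminus0$ from the invertible linear map $M(0)$ to
$G$. So $G:S^{n-1}\to\BR^n\setminus0$ has degree $\pm1$.

Let $H$ be the second row of a completion of $G$ over $B$. The vectors $G(x)$
and $H(x)$ are linearly independent at every $x\in S^{n-1}$. Thus
$(\cos\theta)G+(\sin\theta)H$, for $0\leq\theta\leq\pi$, is a homotopy in
$\BR^n\setminus0$ from $G$ to $-G$. But $\deg(-G)=(-1)^n\deg G=-\deg G$. This
is a contradiction. \eop

\section{Homotopy and completable rows}\label{secHomotopy}

The scaling homotopy in (\ref{real}) is polynomial, so it makes sense over any
field. Two classical theorems take the place of the topology.

\begin{theorem}[Lindel \cite{L}]\label{Lindel}
If $B$ is a regular algebra of finite type over a field, every finitely
generated projective $B[T]$-module is extended from $B$.
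\end{theorem}

\begin{theorem}[Mohan Kumar and Nori; see {\cite[Theorem 17.1]{Sw}}]\label{MKN}
For any field $k$ and any $n\geq3$, the row $(X_1,\ldots,X_n)$ is not
completable over
$k[X_1,\ldots,X_n,Y_1,\ldots,Y_n]/(\sum_{i=1}^nX_iY_i-1)$.
\end{theorem}

\begin{proposition}\label{criterion}
With the notations {\rm(\ref{nota})}, suppose that $B$ is regular and that
$\bX$ is not completable over $B$. Then $\mu(I(f))=n+1$.
\end{proposition}
\pf Otherwise $\mu(I(f))=n$. Take $G,M,M'$ as in (\ref{key}) and (\ref{MM}).
Let $M_T$ and $M'_T$ be obtained from $M$ and $M'$ by multiplying every
variable of $C$ by a new variable $T$. Make this substitution in
$\bX=\bX MM'$ and cancel $T$ in the domain $C[T]$. This gives
$$
\bX=(\bX M_T)M'_T.
$$
Since $\bX$ is unimodular over $B$, the row $\bX M_T$ is unimodular over
$B[T]$. Its kernel $P$ is projective, and $P/TP\cong P/(T-1)P$ by
(\ref{Lindel}).

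At $T=1$ the row is $G$, so $P/(T-1)P$ is free. At $T=0$ it is $\bX M(0)$,
with $M(0)\in GL_n(k)$, so $P/TP$ is isomorphic to the kernel of $\bX$. Hence
$\bX$ is completable over $B$, contrary to the hypothesis. \eop

\noindent{\bf Proof of Theorem \ref{main}.} Take $m=n$ and
$f=\sum X_iY_i-1$. The ring $B$ is smooth over $k$, because
$\sum X_i\,\partial f/\partial X_i=f+1$. Now apply (\ref{conormal}),
(\ref{MKN}) and (\ref{criterion}). When $k$ is infinite of characteristic
$\neq2$, the ring $R$ of (\ref{conormal}) satisfies the hypotheses of
(\ref{claim}). \eop

\subsection{The consequences}\label{secCons}

Adjoining a variable to the ring changes neither $\mu(I)$ nor $\mu(I/I^2)$,
as one sees by setting it equal to zero. So (\ref{Murthy}) fails for all
$N\geq8$ over every field, and for all $N\geq5$ over $\BR$. To pass to prime
ideals, we realize $I$ as a specialization of the ideal of a graph.

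\begin{lemma}\label{graph}
Let $I=(a_1,\ldots,a_n)+I^2$ be an ideal of a ring $A$. There are an element
$e\in1+I$ and an ideal $L$ of $A'=A[T_1,\ldots,T_n]$ such that
$A'/L\cong A_e$, the $A'/L$-module $L/L^2$ is free of rank $n$, and setting
all $T_i=0$ maps $L$ onto $I$.
\end{lemma}
\pf Take $e$ as in (\ref{idem}) and write $e-e^2=\sum a_ib_i$. Put
$$
h_i=a_i+e^2T_i,\qquad \varepsilon=e\Big(1-\sum b_iT_i\Big),\qquad
L=(h_1,\ldots,h_n,1-\varepsilon).
$$
At $T_1=\cdots=T_n=0$ these generators become $a_1,\ldots,a_n,1-e$, which
generate $I$. Direct expansion gives
$$
e(1-\varepsilon)=\sum b_ih_i,
$$
so $L_e=(h_1,\ldots,h_n)A'_e$. The elements $h_i/e^2=T_i+a_i/e^2$ form a
system of variables of $A'_e$ over $A_e$. Thus $A'_e/L_e\cong A_e$, and
$L_e/L_e^2$ is free of rank $n$. Finally, $e$ divides $\varepsilon$, so it is
already a unit modulo $L$. Inverting it therefore changes neither $A'/L$ nor
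$L/L^2$. \eop

\noindent{\bf Proof of Theorem \ref{prime}.} Apply (\ref{graph}) to the ideal
$I$ of (\ref{main}). Since $I$ is proper, $e\neq0$. So $A'/L\cong A_e$ is a
domain of dimension $3n-1$, and $L$ is a prime of height $n$. As $L$ maps onto
$I$, we have $\mu(L)\geq\mu(I)=n+1$. Equality follows from (\ref{idem}). \eop

\begin{remarks}
(1) By \cite[Proposition 4.1]{M0}, which is not affected by the errata, every
local orientation of an ideal containing a monic polynomial has trivial
obstruction class in $\pi_0(Q_{2n})$. So the vanishing of all these classes
does not imply that the ideal has $n$ generators.

(2) None of the varieties constructed here is an affine space. We make no
claim about the epimorphism problem of Abhyankar discussed in \cite{M0}.
\end{remarks}

\section{Monic polynomials and the exact range}\label{secMonic}

The positive part of (\ref{range}) rests on two known theorems.

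\begin{theorem}\label{known}
Let $A=R[X]$, with $R$ noetherian.
\begin{enumerate}
\item {\rm(Quillen \cite{Q}, Suslin \cite{Su})} A finitely generated
projective $A$-module that becomes free after inverting a monic polynomial is
free.
\item {\rm(Mandal \cite{M2})} If a proper ideal $I$ of $A$ contains a monic
polynomial and $\mu(I/I^2)\geq\dim(A/I)+2$, then $\mu(I)=\mu(I/I^2)$.
\end{enumerate}
\end{theorem}

\noindent{\bf Proof of Theorem \ref{range}(1).} The case $n\geq d+2$ is
(\ref{known})(2). The argument for $n\leq2$ is standard (see
\cite[proof of Theorem 3.2]{D}), and we include it for completeness. Let
$g\in I$ be monic. If $n=1$, then $I$ is locally principal and contains the
nonzerodivisor $g$, so it is projective of rank one. Since $I_g=A_g$, it is
free by (\ref{known})(1).

Let $n=2$, and take $a_1,a_2,e$ as in (\ref{idem}). The row $(a_1,a_2)$
generates $I_e$, and the row $(1,0)$ generates $I_{1-e}=A_{1-e}$. Over
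$A_{e(1-e)}$ the row $(a_1,a_2)$ is unimodular, hence is the first row of a
matrix in $SL_2$. Patching along this matrix gives a projective $A$-module $P$
of rank two, with $\wedge^2P\cong A$, that maps onto $I$. The surjection
$P_g\to I_g=A_g$ splits, and its kernel is isomorphic to
$\wedge^2P_g\cong A_g$. So $P_g$ is free, and $P$ is free by
(\ref{known})(1). \eop

For the negative part, (\ref{real}) supplies an example of dimension $n-1$
when $n$ is odd. When $n$ is even, we replace the sphere by a generic Fermat
hypersurface and use the Steenrod operation $\CP^1$. From now on, $p$ is an
odd prime and cohomology has coefficients in $\BF_p$. Let $\iota$ generate
$H^{2n-1}(\BC^n\setminus0)$, and let $\rho:GL_n(\BC)\to\BC^n\setminus0$ send a
matrix to its first row. We use the following computation of Borel and Serre
\cite{BoS}. The ring $H^*(GL_n(\BC))$ is an exterior algebra on classes
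$e_1,\ldots,e_n$, with $\deg e_j=2j-1$, such that
\begin{equation}\label{steenrod}
e_n=\pm\rho^*\iota,\qquad
\CP^1e_j=\pm(j-1)e_{j+p-1}\quad{\rm for}~j+p-1\leq n,
\end{equation}
after a suitable normalization of $\iota$.

\begin{lemma}\label{Fermat}
Let $n\geq4$ be even and let $p$ be a prime dividing $n-1$. Let
$k=\BC(t_1,\ldots,t_n)$ be a rational function field, and put
$f=\sum_{i=1}^nt_iX_i^p-1$. Then $\bX$ is not completable over
$k[X_1,\ldots,X_n]/(f)$.
\end{lemma}
\pf Suppose it is. Clearing denominators, we find a nonzero
$h\in\BC[t_1,\ldots,t_n]$ and an invertible matrix $\sigma$ over
$\BC[t_1,\ldots,t_n,h^{-1}][X_1,\ldots,X_n]/(f)$ with first row $\bX$. Choose
$r_i>0$ such that, on the torus $|t_i|=r_i$, one term of $h$ exceeds the sum
of the others in absolute value. The substitution $t_i\mapsto r_it_i$,
$X_i\mapsto r_i^{-1/p}X_i$ preserves $f$ and multiplies $\bX$ by a constant
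invertible diagonal matrix. So we may assume that $h$ has no zero on
$(S^1)^n$.

Put
$$
W=\{(t,x)\in S^1\times\BC:tx^p\in\BR_{\geq0}\},\qquad
W_0=\{(t,x)\in W:x\neq0\}.
$$
The space $W$ deformation retracts onto $S^1\times\{0\}$. The projection
$x:W_0\to\BC\setminus0$ is a homeomorphism, and $t=(|x|/x)^p$ on $W_0$. Hence
$H^1(W)\to H^1(W_0)$ is zero. By the long exact sequence, $H^*(W,W_0)$ is
concentrated in degrees $1$ and $2$, and
$x^*:H^2(\BC,\BC\setminus0)\to H^2(W,W_0)$ is an isomorphism. Since $\CP^1$
raises degrees by $2(p-1)\geq4$, it vanishes on $H^*(W,W_0)$.

Let $\Omega\subseteq W^n$ be the open set where $x=(x_1,\ldots,x_n)\neq0$. The
pair $(W^n,\Omega)$ is the $n$-fold product of $(W,W_0)$. The K\"unneth and
Cartan formulas give:
\begin{enumerate}
\item[(i)] $x^*:H^{2n}(\BC^n,\BC^n\setminus0)\to H^{2n}(W^n,\Omega)$ is
injective;
\item[(ii)] $\CP^1$ vanishes on $H^*(W^n,\Omega)$.
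\end{enumerate}

On $\Omega$, the function $\lambda=(\sum t_ix_i^p)^{1/p}$ is real and
positive, and the point $(t,x/\lambda)$ satisfies $f=0$ and $h\neq0$. So
$\tau(t,x)=\lambda\,\sigma(t,x/\lambda)$ defines a continuous map
$\tau:\Omega\to GL_n(\BC)$ with $\rho\tau=x$. Take $j=n-p+1$ in
(\ref{steenrod}). Since $j-1\equiv1\pmod p$, we get $\rho^*\iota=\CP^1\xi$ for
some class $\xi$. Let $\delta$ denote the coboundary map of a pair. Then, by
(ii),
$$
x^*\delta\iota=\delta x^*\iota=\delta\,\CP^1\tau^*\xi
=\CP^1\delta\,\tau^*\xi=0.
$$
As $\delta\iota\neq0$, this contradicts (i). \eop

\noindent{\bf Proof of Theorem \ref{range}(2).} Take $m=0$. If $n$ is odd, use
the polynomial $f$ of (\ref{real}). If $n$ is even, use the polynomial $f$ of
(\ref{Fermat}). In that case $B$ is smooth, because
$\sum X_i\,\partial f/\partial X_i=p(f+1)$, so (\ref{criterion}) applies. In
both cases $I=I(f)$ has $\mu(I)=n+1$. By (\ref{conormal}), it contains a monic
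polynomial, $\mu(I/I^2)=n$ and $\dim(A/I)=n-1$. Adjoining $d-n+1$ variables to
$R$ raises the dimension to $d$ and preserves the other properties. \eop

\end{document}
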